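\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{cor}{Corollary}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{con}[cor]{Control}
\newtheorem{thm}[cor]{Theorem}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\oR}{\overline{R}}
\newcommand{\op}{\overline{p}}
\newcommand{\ee}{\mathbf{e}}

\title[The Invariant Measure without Isotropy]{The Invariant Measure for Weakly Disordered Diffusions without Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider diffusions on $\Rd$, $d\geq 3$, whose coefficients are stationary, have a finite range of dependence, and are close in mean to those of Brownian motion. No symmetry is assumed. We prove that the environment seen from the particle has a unique absolutely continuous invariant measure, and that its density $\rho$ satisfies $\PP(\abs{\log\rho}\geq h)\leq C\exp(-ch^d)$. The exponent $d$ is optimal. We also prove a quenched local limit theorem and a quenched invariance principle.
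\end{abstract}

\maketitle

\section{Introduction}

Fehrman \cite{F}, building on the renormalization of Sznitman and Zeitouni \cite{SZ}, constructed an absolutely continuous invariant measure for the environment seen from a diffusion in dimension $d\geq3$. There the coefficients are an isotropic and uniformly small perturbation of those of Brownian motion, and the density is only shown to be integrable. In this paper we remove the isotropy, require the perturbation to be small only in mean, and obtain the optimal tail estimate for the density.

The environment consists of a symmetric matrix $A(x,\omega)$ and a vector $b(x,\omega)$, defined for $x\in\Rd$ and for $\omega$ in a probability space $(\Omega,\mathcal{F},\PP)$. For a measure-preserving group $\{\tau_x\}_{x\in\Rd}$,
\begin{equation}\label{stationary} A(x+y,\omega)=A(x,\tau_y\omega)\;\;\textrm{and}\;\;b(x+y,\omega)=b(x,\tau_y\omega).\end{equation}
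For some $\nu>1$ and every $\omega$,
\begin{equation}\label{bounded} \nu^{-1}I\leq A\leq\nu I,\;\;\abs{b}\leq\nu,\;\;\textrm{and $A$ and $b$ are $\nu$-Lipschitz in $x$.}\end{equation}
For some $R>0$, whenever $U,V\subset\Rd$ are at distance at least $R$,
\begin{equation}\label{finitedep} \sigma(A(x),b(x)\;|\;x\in U)\;\;\textrm{and}\;\;\sigma(A(x),b(x)\;|\;x\in V)\;\;\textrm{are independent.}\end{equation}
Finally, the disorder is weak in the sense that
\begin{equation}\label{small} \EE\left(\abs{b(0)}+\abs{A(0)-I}\right)\leq\eta_0.\end{equation}
This allows defects of order one, provided that they are rare.

Let $P_{x,\omega}$ be the law of the diffusion $X$ started at $x$ with generator $\frac12\tr(AD^2)-b\cdot D$, and let $p_t(x,y)$ be its transition density. A probability measure $\pi$ on $(\Omega,\mathcal F)$ is invariant if, for all $t\geq0$ and $E\in\mathcal F$,
$$\pi(E)=\int_\Omega P_{0,\omega}(\tau_{X_t}\omega\in E)\;d\pi.$$
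Our main result is the following.

\begin{thm}\label{i_main} Let $d\geq3$. There exists $\eta_0=\eta_0(d,\nu,R)>0$ such that, under (\ref{stationary})--(\ref{small}), there is a unique invariant probability measure $\pi$ which is absolutely continuous with respect to $\PP$. It is ergodic and equivalent to $\PP$. For constants $C,c>0$ depending only on $d$, $\nu$ and $R$, its density $\rho=d\pi/d\PP$ satisfies
\begin{equation}\label{i_tail}\PP\left(\abs{\log\rho}\geq h\right)\leq C\exp(-ch^d)\;\;\textrm{for every}\;\;h\geq0.\end{equation}
In particular, $\rho$ and $1/\rho$ have finite moments of every order.\end{thm}

The estimate (\ref{i_tail}) is optimal even within the class of environments treated in \cite{F,SZ}.

\begin{thm}\label{i_sharp} For every sufficiently small $\eta>0$ there is an environment satisfying the hypotheses of Theorem \ref{i_main}, with $A=I$, with $\abs{b}\leq\eta$, and with a law invariant under permutations and reflections of the coordinates, such that $\PP(\abs{\log\rho}\geq h)\geq\exp(-C_\eta h^d)$ for all large $h$.\end{thm}

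The density is identified as the prefactor in a local limit theorem. Without symmetry, the limiting Gaussian may have a drift.

\begin{thm}\label{i_llt} Under the hypotheses of Theorem \ref{i_main} there exist $\gamma=\gamma(d,\nu,R)>0$ and a positive definite matrix $\overline a$ with the following properties. Let $\overline v=-\int_\Omega b(0)\,d\pi$, and let $\op_t(x,\cdot)$ be the Gaussian density with mean $x+t\overline v$ and covariance $t\overline a$. For every $t\geq2$,
\begin{equation}\label{i_llt_1}\PP\Big(\sup_{x\in\Rd}\abs{p_t(x,0)-\rho\,\op_t(x,0)}>t^{-\frac d2-\gamma}\Big)\leq C\exp(-c(\log t)^d).\end{equation}
For almost every $\omega$, under $P_{0,\omega}$, the process $\epsilon(X_{t/\epsilon^2}-t\overline v/\epsilon^2)$ converges in law as $\epsilon\to0$ to Brownian motion with covariance $\overline a$.\end{thm}

The estimates of \cite{SZ} rest on isotropy, so we cannot use them, and we carry out a new renormalization. The velocity is renormalized along with the covariance, and we never need to decide whether it vanishes. All estimates are made in a metric adapted to the current velocity, in which the diffusive and the ballistic regimes are treated together.

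Two estimates are propagated. Control \ref{strong} is an accurate comparison with a Gaussian in $L^q(\Omega)$. Control \ref{regular} is a much rougher comparison, but it fails at time $t$ only with probability $\exp(-(\log t)^d)$. The first implies the second (Proposition \ref{p_regular}), and together they give the first at the next scale (Proposition \ref{p_step}).

The main new ingredient is Proposition \ref{t_main}. It shows that the particle leaves any trap at polynomial cost, outside an event of probability $\exp(-M(\log t)^d)$, where $M$ is large when the disorder is weak. This gain in the constant closes the induction, and the same estimate leads to (\ref{i_tail}).

The multiscale framework, including the linearization about a Gaussian kernel and the counting of bad boxes, is due to Bricmont and Kupiainen \cite{BK} and to \cite{SZ}. See also Bolthausen and Zeitouni \cite{BZ}. Replacing all but the last steps of the diffusion by Gaussian ones, as in Proposition \ref{p_factor}, is the central idea of \cite{F}. The exploration in Section 3 is a multiscale relative of the Lipschitz percolation of Dirr, Dondl, Grimmett, Holroyd and Scheutzow \cite{DDGHS}.

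For random walks, Baur and Bolthausen \cite{BB} and Baur \cite{Ba} weakened isotropy to reflection symmetry, the former for exit laws and the latter for an invariance principle with one balanced direction. Sznitman \cite{S2} proved ballisticity for small perturbations whose mean drift is not too small. For ballistic walks in $d\geq4$, Berger, Cohen and Rosenthal \cite{BCR} constructed an equivalent invariant measure and proved a local limit theorem with a prefactor. The cost $\exp(-(\log t)^d)$ of a trap goes back to Sznitman \cite{S1}, and for ballistic walks in $d\geq4$ Berger \cite{Be} obtained slowdown bounds with every exponent smaller than $d$. When $b=0$ the invariant measure is due to Papanicolaou and Varadhan \cite{PV}, and quantitative estimates are in \cite{AFL,GT}. The recent nonperturbative results \cite{O1,O2} concern the directional zero--one law and the ballisticity of directionally transient walks. To our knowledge, the existence of $\pi$ and the invariance principle were not known for general weak disorder, and (\ref{i_tail}) and (\ref{i_llt_1}) are new in the isotropic case too.

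Our results remain perturbative. We do not prove them without (\ref{small}) or for $d=2$, and the exponent $\gamma$ is not optimal.

Section 2 contains the notation and the inductive controls. Section 3 treats traps, and Section 4 carries out the induction. The density is identified in Section 5, the proofs of Theorems \ref{i_main} and \ref{i_llt} are completed in Section 6, and Theorem \ref{i_sharp} is proved in Section 7.

\section{Preliminaries}

\subsection{Notation}

We write $B_r(x)$ for the open Euclidean ball, $B_r=B_r(0)$, $\kappa_t=(\log t)^2$, and
$$\abs{f}_s=\max_{0\leq k\leq3}s^k\norm{D^kf}_\infty.$$
For finite measures on $\Rd$, which we identify with their densities, let
$$\mathcal W(\mu,\mu')=\sup_{\Lip f\leq1}\int f\,d(\mu-\mu')\;\;\textrm{and}\;\;\mathcal D_s(\mu,\mu')=\sup_{\abs f\leq1,\;\Lip f\leq1/s}\int f\,d(\mu-\mu').$$
For probability measures, these are the minimal values of $E\abs{X-Y}$ and $E(2\wedge\abs{X-Y}/s)$ over couplings, and optimal couplings can be chosen measurably \cite[Chapter 5]{V}.

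The constants $C,c>0$, and the threshold implicit in the word \emph{large}, depend only on $d$, $\nu$ and $R$. In particular they do not depend on the indices $n$ and $n_*$ introduced below. An event depending on $t$ has \emph{overwhelming probability} if its complement has probability at most $C\exp(-c(\log t)^d)$. This property survives intersections of $t^C$ events and the replacement of $t$ by $t^c$. By stationarity, it therefore passes from statements about $B_1$ to statements about $B_{t^C}$.

\subsection{The Random Environment}

As in \cite{F}, the field $\mathcal F$ is generated by the coefficients and $(x,\omega)\mapsto\tau_x\omega$ is measurable. From now on we assume $d\geq3$ and (\ref{stationary})--(\ref{small}). By (\ref{finitedep}) the group $\{\tau_x\}$ is mixing, and hence ergodic. We usually omit $\omega$, and write $R_tf(x)=E_xf(X_t)$.

We use the following classical consequences of (\ref{bounded}), see \cite{A,Fr}. The density $p_t$ is positive and continuous, and
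\begin{equation}\label{aronson} ce^{-C\abs{x-y}^2}\leq p_t(x,y)\leq Ce^{-c\abs{x-y}^2}\;\;\textrm{for}\;\;1\leq t\leq16,\end{equation}
\begin{equation}\label{gradient} p_t\leq C\;\;\textrm{and}\;\;\norm{DR_tf}_\infty\leq C\norm f_\infty\;\;\textrm{for}\;\;t\geq1.\end{equation}
The exponential martingale inequality gives
\begin{equation}\label{crude} P_x\Big(\sup_{u\leq t}\abs{X_u-x}\geq\nu t+\lambda\Big)\leq2d\,e^{-c\lambda^2/t}.\end{equation}
Together with (\ref{aronson}), this implies
\begin{equation}\label{far} p_t(x,y)\leq Ce^{-c\abs{x-y}}\;\;\textrm{for}\;\;t\geq1\;\;\textrm{and}\;\;\abs{x-y}\geq Ct.\end{equation}
The law of the diffusion killed on leaving an open set depends only on the coefficients in that set.

\subsection{The Geometry of the Drift}

A \emph{parameter} is a pair $(a,v)$ with $\frac12I\leq a\leq2I$ and $\abs v\leq1$. Given a parameter, $\op_t(x,\cdot)$ is the Gaussian density with mean $x+tv$ and covariance $ta$, and $\oR_t=\oR_t^{a,v}$ is the corresponding semigroup. We set
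$$X_t^*=\sup_{u\leq t}\abs{X_u-X_0-uv}.$$
Fix a unit vector $\ee$ with $v=\abs v\ee$, and define
$$\psi(s)=s+\abs vs^2\;\;\textrm{and}\;\;\norm x_v=\max\left(\abs{x-(x\cdot\ee)\ee},\;\psi^{-1}(\abs{x\cdot\ee})\right).$$
Since $\psi^{-1}$ is concave, $\norm{x-y}_v$ is a metric. We have $\norm x_v\leq\abs x$ and $\norm{tv}_v\leq\sqrt t$. The ball $Q_s(x)$ of this metric is a cylinder of volume $cs^{d-1}\psi(s)$. For $\lambda\geq1$, a ball $Q_{\lambda s}$ is thus covered by $C\lambda^{d+1}$ balls $Q_s$. The next estimate is uniform in $v$.

\begin{prop}\label{green} For $u\geq s^2$ and $x,z\in\Rd$,
$$\sum_{i=0}^\infty\int_{Q_s(z)}\op_{u+is^2}(x,y)\;dy\leq\frac{Cs}{\sqrt u}.$$\end{prop}

\begin{proof} Consider the times $t=u+is^2$ in an interval $[U,2U)$ with $U\geq u$. For these, $\op_t(x,\cdot)$ is at most $C$ times the density of $x+tv+2\sqrt UZ$, where $Z$ is a standard Gaussian vector. The component orthogonal to $\ee$ falls in the cross-section of $Q_s(z)$ with probability at most $C(s/\sqrt U)^{d-1}\leq Cs^2/U$.

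If $\abs vs\leq1$, the component along $\ee$ falls in the required interval with probability at most $Cs/\sqrt U$, and there are at most $CU/s^2$ times. If $\abs vs>1$ then, for each value of $Z$, it does so for at most $1+2\psi(s)/(\abs vs^2)\leq5$ of the times. In both cases $[U,2U)$ contributes at most $Cs/\sqrt U$. Sum over $U=2^ku$.\end{proof}

\subsection{The Inductive Controls}

The constants are chosen in the following order. First, $c_0$ is the constant produced in the proof of Proposition \ref{p_regular}, and depends only on $d$ and $\nu$. Next, $C_*\geq1$ is the constant of Proposition \ref{t_main}, and depends only on $d$, $\nu$, $R$ and $c_0$. We then set
\begin{equation}\label{constants}\theta=\frac1{44d},\quad\beta=\frac\theta{20},\quad\epsilon_0=\frac1{10(C_*+2)},\quad\delta=\frac{\epsilon_0\beta}{12},\quad\alpha=\frac\delta{10},\quad q=\frac{200d}\alpha,\end{equation}
and define
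$$L_0=2,\quad\ell_n=\lceil L_n^\alpha\rceil,\quad L_{n+1}=\ell_nL_n.$$
Then we fix a large integer $n_*$, and write $t_*=L_{n_*}^2$ and $k_*=\lfloor\log_4t_*\rfloor$. The constant $\eta_0$ is chosen last.

Given a parameter and $t\geq1$, a point $x$ is \emph{$t$-regular} if
\begin{equation}\label{reg}\mathcal W\left(p_t(x,\cdot),\op_t(x,\cdot)\right)\leq\sqrt t\,(t\vee t_*)^{-\delta}\;\;\textrm{and}\;\;P_x(X_t^*\geq\lambda\sqrt t)\leq2e^{-c_0\lambda}\;\;\textrm{for all}\;\;\lambda\geq0.\end{equation}

\begin{con}[at time $t$]\label{regular} Outside an event of probability at most $\exp(-(\log(t\vee t_*))^d)$, every point of $B_1$ is $t$-regular.\end{con}

\begin{con}[at level $n\geq n_*$]\label{strong} There are parameters $(a_k,v_k)_{k\leq n}$, equal to $(I,0)$ for $k\leq n_*$, such that
$$\abs{a_{k+1}-a_k}+L_k\abs{v_{k+1}-v_k}\leq L_k^{-1/8}\;\;\textrm{for}\;\;k<n,$$
and such that, for every $k\leq n$ and every deterministic $f$,
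$$\big\|\big(R_{L_k^2}-\oR^{a_k,v_k}_{L_k^2}\big)f(0)\big\|_{L^q(\Omega)}\leq L_k^{-1/4}\abs f_{L_k}.$$\end{con}

A parameter $(a,v)$ is \emph{$n$-admissible} if
$$\abs{a-a_k}+L_k\abs{v-v_k}\leq2(L_k\vee L_{n_*})^{-1/8}\;\;\textrm{for every}\;\;k\leq n.$$
Since $n_*$ is large, $(a_n,v_n)$ is $n$-admissible. If the sequence continues indefinitely, its limit is $n$-admissible for every $n$. Sections 3 and 4 prove the following theorem.

\begin{thm}\label{induction} If $n_*$ is large and $\eta_0$ is sufficiently small, there is a parameter $(\overline a,\overline v)$ for which Control \ref{regular} holds at every time $t\geq1$.\end{thm}

\section{The Escape from Traps}

The next proposition is a polynomial lower bound for the transition density. Its exponent $C_*$ does not depend on $k_*$, while its probability of failure improves with $k_*$.

\begin{prop}\label{t_main} Fix a parameter and a large integer $T$, and suppose that Control \ref{regular} holds at all times in $[1,T]$. There is a deterministic $z_T$ with $\abs{z_T}\leq2T$ such that, outside an event of probability at most $\exp(-ck_*(\log T)^d)$,
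$$p_T(x,y)\geq T^{-C_*}\;\;\textrm{for all}\;\;x\in B_1\;\;\textrm{and}\;\;y\in B_{\sqrt T/2}(x+z_T).$$\end{prop}

\begin{proof} Let $K=\log_2T$. We will define $z_T$ and show that for each $\abs\xi\leq\sqrt T$, outside an event of probability at most $\exp(-ck_*K^d)$,
\begin{equation}\label{t_goal}P_x\left(\abs{X_T-z_T-\xi}\leq1\right)\geq T^{-C}\;\;\textrm{for all}\;\;x\in B_1.\end{equation}
The proposition follows on applying this at time $T-1$ for all such $\xi\in d^{-1}\mathbb Z^d$, using (\ref{aronson}) for the last unit of time, and renaming $z_{T-1}$.

To prove (\ref{t_goal}) we steer the particle along a curve, using long steps where the environment permits and short steps elsewhere. We show that on some curve only $CK$ steps are needed.

\emph{Step 1: Open sites.} For each $i\geq0$ fix a maximal $2^i$-separated set for $\norm\cdot_v$. A \emph{site} of level $i$ is a pair $(z,i)$ with $z$ in this set. It is \emph{open} if, whenever $\norm{x-z}_v\leq3\cdot2^i$ and $\abs{y-x-4^iv}\leq7\cdot2^i$,
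$$P_x\left(\abs{X_{4^i}-y}\leq2^{i-1}\;\textrm{and}\;X_u\in Q_{\Lambda2^i}(z)\;\textrm{for all}\;u\leq4^i\right)\geq c_1.$$
Otherwise it is \emph{closed}. This depends only on the coefficients in $Q_{\Lambda2^i}(z)$.

We choose $c_1$ so that, for all such $x$ and $y$, the measure $\op_{4^i}(x,\cdot)$ gives mass at least $3c_1$ to $B_{2^{i-2}}(y)$. By (\ref{aronson}) we may require the same of $p_{4^i}(x,\cdot)$ when $i\leq2$. We then choose $\Lambda\geq R\vee10$ so that $P_x(X^*_{4^i}\geq(\Lambda-5)2^i)\leq c_1$ if $x$ is $4^i$-regular, and for every $x$ if $i\leq2$.

Sites of level at most two are then always open. Since $4t_*^{-\delta}\leq c_1$, any site is open if all $x$ with $\norm{x-z}_v\leq3\cdot2^i$ are $4^i$-regular. These points are covered by $C2^{i(d+1)}$ unit balls, and $(\log4)^d>2$. So, for $4^i\leq T$,
\begin{equation}\label{t_closed}\PP\left((z,i)\;\textrm{is closed}\right)\leq e^{-w_i},\;\;\textrm{where}\;\;w_i=(i\vee k_*)^d.\end{equation}

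\emph{Step 2: The curves.} For a constant $H\geq8$ to be fixed, define the nonincreasing function
$$h(s)=H+Kk_*^{\frac1{d-1}}(k_*\vee\log_2s)^{-\frac d{d-1}}\;\;\textrm{for}\;\;s\geq1.$$
It satisfies
\begin{equation}\label{t_h}\sum_{0\leq i\leq K}h(2^i)\leq CK\;\;\textrm{and}\;\;h(s)^{1-d}\leq\frac{(k_*\vee\log_2s)^d}{k_*K^{d-1}}.\end{equation}
Let $g$ solve $g'=1/(gh(g))$ on $[0,T/2]$ with $g(0)=1$, and extend it by $g(t)=g(T-t)$. Then $\abs{(g^2)'}\leq2/H$, so $1\leq g\leq\sqrt T/2$. Set
$$G(t)=\int_0^t\frac{du}{g(u)}\;\;\textrm{and}\;\;F(t)=G(t\wedge(T-t))=\int_1^{g(t)}h(s)\;ds.$$
By (\ref{t_h}),
\begin{equation}\label{t_F}(g-1)h(g)\leq F\leq CKg\;\;\textrm{and}\;\;\int_0^T\frac{dt}{g^2}=2\int_1^{g(T/2)}h(s)\frac{ds}s\leq CK.\end{equation}
Let $z_T=Tv+G(T)\ee$. For $\zeta$ in the unit ball of $\ee^\perp$, the curve
$$\Gamma_\zeta(t)=tv+G(t)\ee+F(t)\zeta+t\xi/T$$
joins $0$ to $z_T+\xi$. Since $\abs\xi/T\leq1/(2g)$,
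\begin{equation}\label{t_speed}\abs{\Gamma_\zeta'-v}\leq\frac3g\;\;\textrm{and}\;\;\frac{\psi(g)}{2g^2}\leq\Gamma_\zeta'\cdot\ee\leq\frac{2\psi(g)}{g^2}.\end{equation}
The coordinate $\Gamma_\zeta(t)\cdot\ee$ is increasing and does not depend on $\zeta$. Define $\sigma_0(y)=g(t)$ if $y\cdot\ee=\Gamma_\zeta(t)\cdot\ee$, and $\sigma_0(y)=1$ if there is no such $t$.

By (\ref{t_speed}) and $\psi'(s)\leq2\psi(s)/s$, the function $\psi(\sigma_0)$ is $(4/H)$-Lipschitz in $y\cdot\ee$. Because $\psi^{-1}$ is subadditive and $\psi(\lambda s)\geq\lambda^2\psi(s)$ for $\lambda\leq1$, the function $\sigma_0$ is $(2/\sqrt H)$-Lipschitz for $\norm\cdot_v$. We fix $H$ so that $2/\sqrt H\leq1/(12\Lambda)$.

\emph{Step 3: The exploration.} Let $\mathcal S$ be the finite set of sites $(z,i)$ such that $\sigma_0(z)>2^{i-1}$ and $z$ is within $\norm\cdot_v$-distance $2^i$ of one of the curves. These sites satisfy $4^i\leq T$. If $2^k\leq\sigma_0(z)<2^{k+1}$, we call $j=k+1-i\geq0$ the \emph{depth} of the site.

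A site is \emph{active} for a function $\sigma$ if $2^{i-1}<\sigma(z)<2^{i+2}$. Start from $\sigma=\sigma_0$. As long as $\mathcal S$ contains a closed active site, select the first one in a fixed enumeration, and replace $\sigma$ by
\begin{equation}\label{t_update}\sigma'=\sigma\wedge\left(2^{i-1}+\tfrac1{12}\norm{\cdot-z}_v\right).\end{equation}
A selected site is never active again, so the procedure stops. Let $S$ be the set of selected sites and $\overline\sigma$ the final function. All the functions that occur are $\frac1{12}$-Lipschitz for $\norm\cdot_v$ and lie between $1$ and $\sigma_0$. Every site of $\mathcal S$ which is active for $\overline\sigma$ is open.

We claim that, for every $\zeta$ and $x\in B_1$,
\begin{equation}\label{t_chain}P_x\left(\abs{X_T-z_T-\xi}\leq1\right)\geq c_1^{16I_\zeta},\;\;\textrm{where}\;\;I_\zeta=\int_0^T\overline\sigma(\Gamma_\zeta(t))^{-2}\;dt.\end{equation}
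Suppose that at an integer time $t<T$ the particle is within Euclidean distance $\overline\sigma(\Gamma_\zeta(t))$ of $\Gamma_\zeta(t)$. Let $2^i\leq\overline\sigma(\Gamma_\zeta(t))<2^{i+1}$. Since $4^i\leq g(t)^2\leq1+2(T-t)/H$, we have $t+4^i\leq T$.

For $0\leq u\leq4^i$ we have $g(t+u)^2\geq\frac344^i$, so (\ref{t_speed}) gives $\abs{\Gamma_\zeta(t+u)-\Gamma_\zeta(t)-uv}\leq5\cdot2^i$. Hence $\norm{\Gamma_\zeta(t+u)-\Gamma_\zeta(t)}_v\leq6\cdot2^i$, and
$$2^{i-1}\leq\overline\sigma(\Gamma_\zeta(t+u))\leq2^{i+2}.$$
A site $(z,i)$ with $\norm{z-\Gamma_\zeta(t)}_v\leq2^i$ belongs to $\mathcal S$ and is active for $\overline\sigma$, so it is open. With probability at least $c_1$, the particle is therefore within $2^{i-1}\leq\overline\sigma(\Gamma_\zeta(t+4^i))$ of the curve at time $t+4^i$. Each such step contributes at least $1/16$ to $I_\zeta$, and $\overline\sigma=1$ at both ends of the curve. This proves (\ref{t_chain}).

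\emph{Step 4: The cost of one site.} Let $\mu$ be the occupation measure of $\Gamma_\zeta$, averaged over uniformly distributed $\zeta$. The average of $I_\zeta$ is $\int\overline\sigma^{-2}d\mu$. By (\ref{t_F}) and (\ref{t_speed}), at points where $\sigma_0\geq2$ the density of $\mu$ is at most
\begin{equation}\label{t_density}\frac{C}{F^{d-1}\,\Gamma_\zeta'\cdot\ee}\leq\frac{C\sigma_0^{3-d}}{h(\sigma_0)^{d-1}\psi(\sigma_0)}.\end{equation}
Consider the update (\ref{t_update}) at a site of level $i\geq3$ and depth $j=k+1-i$, and a point $y$ with $\sigma'(y)<\sigma(y)$. Then $2^{i-1}+\norm{y-z}_v/12<\sigma_0(y)$. The Lipschitz bound on $\sigma_0$ shows that $\norm{y-z}_v\leq C2^k$, and that $\sigma_0(y)\geq4$ is comparable to $2^k$.

Since $\sigma$ is $\frac1{12}$-Lipschitz and $\sigma(z)<2^{i+2}$, we also have $\sigma(y)-\sigma'(y)\leq2^{i+2}$. Therefore
$$\sigma'(y)^{-2}-\sigma(y)^{-2}\leq C2^i\left(2^i+\norm{y-z}_v\right)^{-3}.$$
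As $d\geq3$, the function $s^{d-4}\psi(s)$ is nondecreasing. The integral of the right side over $Q_{C2^k}(z)$ is thus at most
$$C2^i\sum_{l=i}^{k+C}2^{l(d-4)}\psi(2^l)\leq C(j+1)2^i2^{k(d-4)}\psi(2^k).$$
By (\ref{t_h}) and (\ref{t_density}), the update increases $\int\sigma^{-2}d\mu$ by at most
$$C(j+1)2^{-j}\frac{(k_*\vee k)^d}{k_*K^{d-1}}\leq\frac{Cw_i}{(j+1)^2k_*K^{d-1}}.$$
Summing over the updates and using (\ref{t_F}),
\begin{equation}\label{t_cost}\int\overline\sigma^{-2}d\mu\leq CK+\frac{C\,\Xi(S)}{k_*K^{d-1}},\;\;\textrm{where}\;\;\Xi(S)=\sum_{(z,i)\in S}\frac{w_i}{(j+1)^2}.\end{equation}

\emph{Step 5: The probability of a large cost.} Call two sites of $\mathcal S$ with levels $i'\leq i$ \emph{adjacent} if $\norm{z-z'}_v\leq3\Lambda2^i$. By (\ref{finitedep}), the states of pairwise nonadjacent sites are independent.

A site is adjacent to at most $C$ sites of the same level. It is also adjacent to at most $C$ sites of the same depth. Indeed, adjacency implies $\abs{\sigma_0(z')-\sigma_0(z)}\leq\sigma_0(z)/2$, so the levels of two such sites differ by at most one. A set of sites with a common level, or a common depth, can thus be split into $C$ independent families. By (\ref{t_closed}), its sites are all closed with probability at most $\exp(-c\sum w_i)$.

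Let $S'\subset\mathcal S$ be a deterministic set of sites of level at least three. Apply this bound to each level $i$ and each depth $j$ of $S'$, and take the geometric mean of the results with exponents $ci^{-2}$ and $c(j+1)^{-2}$, whose sum is at most one. We obtain
\begin{equation}\label{t_peierls}\PP(S=S')\leq e^{-c\,\Xi(S')}\prod_{(z,i)\in S'}\lambda_i,\;\;\textrm{where}\;\;\lambda_i=e^{-c(i\vee k_*)}\geq e^{-cw_i/i^2}.\end{equation}

We now count the possible values of $S$. Call a site of $\mathcal S$ a \emph{root} if it is active for $\sigma_0$. A root of level $i$ is within $\norm\cdot_v$-distance $2^i$ of a point $\Gamma_\zeta(t)$ with $2^{i-2}\leq g(t)\leq2^{i+3}$. These times form at most two intervals, of length at most $C4^ih(2^i)$. By (\ref{t_F}) and (\ref{t_speed}), over each interval the curves stay in a cylinder of length $Ch(2^i)\psi(2^i)$ and radius $CK2^i$. There are thus at most $CK^{d-1}h(2^i)$ roots of level $i$, and by (\ref{t_h}) at most $CK^d$ roots in all.

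If a selected site $(z,i)$ is not a root then, at the time of its selection, $\sigma(z)=2^{i'-1}+\norm{z-z'}_v/12$ for an earlier selected site $(z',i')$. We call one such site its parent. Since $\norm{z-z'}_v\leq48\cdot2^i$, every site has at most $C$ possible children at each level. So $S$ is the vertex set of a forest growing from roots.

As $k_*$ is large, $C\sum_i\lambda_i\leq1/4$. Give a tree the weight $\prod\lambda_i$, taken over all vertices but the first. By induction on the height, and since $e^{2/4}\leq2$, the finite trees growing from a given site have total weight at most $2$. Hence the sum of $\prod_{S'}\lambda_i$ over all possible values $S'$ is at most $3^{CK^d}$. By (\ref{t_peierls}), and because $k_*$ is large,
$$\PP\left(\Xi(S)>k_*K^d\right)\leq\exp(-ck_*K^d+CK^d)\leq\exp(-\tfrac c2k_*K^d).$$
Outside this event, (\ref{t_cost}) provides a $\zeta$ with $I_\zeta\leq CK$, and (\ref{t_chain}) gives (\ref{t_goal}).\end{proof}

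\section{The Propagation of the Controls}

We first deduce Control \ref{regular} from Control \ref{strong}. The particle leaves the few bad regions of a very small scale by means of Proposition \ref{t_main}. After that it is unlikely to meet a bad region of any larger scale.

\begin{prop}\label{p_couple} Assume Control \ref{strong} at level $n$, and let $(a,v)$ be $n$-admissible. Let $t\leq L_n^2$ be large, and suppose that Control \ref{regular} holds at all times in $[1,t/2]$. Outside an event of probability at most $\exp(-ck_*(\log t)^d)+\exp(-(\log t)^{d+1})$,
$$\mathcal D_{\sqrt t}\left(p_t(x,\cdot),\op_t(x,\cdot)\right)\leq t^{-\epsilon_0\beta/5}\;\;\textrm{for all}\;\;x\in B_1.$$\end{prop}

\begin{proof} \emph{Step 1: The bad sets.} Let $s=L_k$ satisfy $t^{\epsilon_0/2}\leq s^2\leq t/2$. By admissibility and Control \ref{strong},
\begin{equation}\label{p_c1}\norm{(R_{s^2}-\oR_{s^2})f(0)}_{L^q}\leq Cs^{-1/8}\abs f_s.\end{equation}
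Let $\mu_x$ be the law of $X_{s^2}$ under $P_x$, restricted to the event $X^*_{s^2}<\kappa_ts$. It depends only on the coefficients in $Q_{2\kappa_ts}(x)$. By Control \ref{regular}, its missing mass has $L^q$ norm at most $1/s$.

Let $\varphi$ be a standard mollifier at scale $\epsilon s$, where $\epsilon=s^{-2\theta}$, and let $B=B_{2\kappa_ts}(s^2v)$. If $\abs f\leq1$ and $\Lip f\leq1/s$, then $(f\mathbf 1_B)*\varphi$ is bounded by one and is within $\epsilon$ of $f$ on $B_{\kappa_ts}(s^2v)$. Hence $\mathcal D_s(\mu_0,\op_{s^2}(0,\cdot))$ is at most
$$C\epsilon+CP_0(X^*_{s^2}\geq\kappa_ts)+\int_B\abs{(R_{s^2}-\oR_{s^2})\varphi(\cdot-z)(0)}\;dz.$$
Since $\abs\varphi_s\leq C(\epsilon s)^{-d}\epsilon^{-3}$ and $2\theta(d+5)\leq1/8$, the estimate (\ref{p_c1}) gives
$$\norm{\mathcal D_s(\mu_0,\op_{s^2}(0,\cdot))}_{L^q}\leq C\epsilon+C\kappa_t^d\epsilon^{-d-3}s^{-1/8}\leq Cs^{-2\theta}.$$

Call $x\in s^{-1}\mathbb Z^d\cap B_{2t^3}$ \emph{defective} if $\mathcal D_s(\mu_x,\op_{s^2}(x,\cdot))>s^{-\theta}$. By (\ref{constants}), the expected number of defective points is at most $t^{4d}(Cs^{-\theta})^q\leq1$. Let $N=\lceil(\log t)^{d+1}\rceil$. By (\ref{finitedep}), the probability that there are $N$ defective points at mutual $\norm\cdot_v$-distances at least $5\kappa_ts$ is at most $1/N!$.

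If $x$ is not defective, then testing with a constant shows that $\mu_x$ has missing mass at most $s^{-\theta}$. Using (\ref{gradient}) to pass from the lattice to all points, we conclude that, outside an event of probability $1/N!$,
\begin{equation}\label{p_c2}\mathcal B_s=\left\{x\in B_{t^3}\;|\;\mathcal D_s(p_{s^2}(x,\cdot),\op_{s^2}(x,\cdot))>3s^{-\theta}\right\}\;\;\textrm{is covered by $N$ balls}\;\;Q_{6\kappa_ts}.\end{equation}

\emph{Step 2: The scales.} We define times $t_J>\dots>t_0$ downwards from $t_J=t$. Given $t_j>t^{\epsilon_0}$, let $s_j$ be the largest $L_k$ with $L_k^2\leq t_j^{1-2\beta}$. Choose an integer $m_j$ such that
$$t_{j-1}=t_j-m_js_j^2\in[t_j^{1-\beta},2t_j^{1-\beta}].$$
We stop at the first time which is at most $t^{\epsilon_0}$, and index so that it is $t_0$. Then $J\leq C$. Let $s_0$ be the largest $L_k$ with $L_k^2\leq t_0$. By (\ref{constants}), for $1\leq j\leq J$,
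\begin{equation}\label{p_c3}s_j^2\geq t_j^{1-3\beta},\qquad m_js_j^{-\theta/2}\leq t_j^{-\beta},\qquad s_0^2\geq t_1^{1-3\beta/2},\qquad s_0^{1-\theta/2}\leq t_1^{-\beta}s_1.\end{equation}
Let $T=\lceil t_0^2\rceil$. From now on we work on the event where (\ref{p_c2}) holds for $s_0,\dots,s_J$, and where the bound of Proposition \ref{t_main} holds for all starting points in $B_{t^2}$. Its complement has the probability allowed in the statement.

\emph{Step 3: A good starting point.} Let $y\in B_{t^2}\setminus\mathcal B_{s_0}$. Observe the diffusion from $y$ along one step of duration $s_0^2$, and then, for $j=1,\dots,J$, along a stage of $m_j$ steps of duration $s_j^2$. The total time is $t'=t-t_0+s_0^2$.

At each step, conditionally on the past, couple the increment of $X$ optimally for $\mathcal D_{s_j}$ with the Gaussian increment of the same duration. The Gaussian increments are independent, and define a walk $Z$ started at $y$. If a step of duration $s_j^2$ starts in $B_{t^3}\setminus\mathcal B_{s_j}$, the two increments differ by more than $s_j^{1-\theta/2}$ with probability at most $3s_j^{-\theta/2}$. By (\ref{p_c3}), the sum of these probabilities over all steps is at most $Ct_1^{-\beta}$. As long as no such failure occurs, $\abs{X-Z}\leq Ct_1^{-\beta}s_j\leq s_j$ at the steps of stage $j\geq1$.

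Stage $j\geq1$ begins at the time $t_{j-1}-t_0+s_0^2\geq t_j^{1-3\beta/2}$. By (\ref{p_c2}) and Proposition \ref{green}, the probability that $Z$ begins a step of this stage within distance $s_j$ of $\mathcal B_{s_j}$ is at most
$$CN\kappa_t^{d+1}s_j\,t_j^{-1/2+3\beta/4}\leq CN\kappa_t^{d+1}t_j^{-\beta/4}.$$
By (\ref{crude}), $X$ leaves $B_{t^3}$ with probability at most $e^{-t}$. Considering the first step at which one of these three events occurs, and using $t_1>t^{\epsilon_0}$ and $s_J\leq t^{1/2-\beta}$, we find
\begin{equation}\label{p_c4}\mathcal D_{\sqrt t}\left(p_{t'}(y,\cdot),\op_{t'}(y,\cdot)\right)\leq CN\kappa_t^{d+1}t^{-\epsilon_0\beta/4}.\end{equation}

\emph{Step 4: An arbitrary starting point.} The volume of $\mathcal B_{s_0}$ is at most $CN(\kappa_ts_0)^{d+1}$, which is much smaller than $T^{d/2}$. So Proposition \ref{t_main} gives $P_y(X_T\notin\mathcal B_{s_0})\geq T^{-C_*}$ for every $y\in B_{t^2}$.

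Let $x\in B_1$, and let $\tau$ be the first multiple of $T$ with $X_\tau\notin\mathcal B_{s_0}$. Since $T^{C_*+2}\leq t^{1/4}$, we have $P_x(\tau>t^{1/4})\leq2e^{-T/2}$. On the complement, $\abs{\tau+t'-t}\leq2t^{1/4}$. By (\ref{crude}), both $\abs{X_\tau-x}$ and $\abs{X_{\tau+t'}-X_t}$ are at most $t^{1/3}$, except with probability $1/t$. The claim follows from the strong Markov property at $\tau$ and (\ref{p_c4}).\end{proof}

\begin{prop}\label{p_regular} If $\eta_0$ is sufficiently small, then Control \ref{strong} holds at level $n_*$. Moreover, if it holds at a level $n\geq n_*$ and $(a,v)$ is $n$-admissible, then Control \ref{regular} holds at all times in $[1,L_n^2]$.\end{prop}

\begin{proof} We begin with $t\leq t_*$. By (\ref{small}) and the Lipschitz bound, for any $r$ and $\eta>0$, the probability that $\abs b+\abs{A-I}\leq\eta$ throughout $B_r$ tends to one as $\eta_0\to0$. Take $r$ large and $\eta$ small in terms of $t_*$, and write $dX=-b\,dt+A^{1/2}dW$. On this event, by (\ref{crude}), the quantity $E_x\abs{X_t-x-W_t}$ is as small as we wish, uniformly for $x\in B_1$ and $t\leq t_*$. This gives Control \ref{strong} at level $n_*$.

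Admissibility gives $t\abs v+\sqrt t\abs{a-I}\leq2\sqrt t\,t_*^{-1/16}$, and the first bound in (\ref{reg}) follows. Until the exit from $B_r$, the drift contributes at most $\sqrt t$ to $X_t^*$. The second bound in (\ref{reg}) thus follows from the exponential martingale inequality for $\lambda\sqrt t\leq r/2$, and from (\ref{crude}) for larger $\lambda$. The constant $c_0$ needed here depends only on $d$ and $\nu$.

Now let $t_*<t\leq L_n^2$, and suppose inductively that Control \ref{regular} holds on $[1,t/2]$. Apply Proposition \ref{p_couple} at time $t$ and at all integer times in $[t^{1/4},t]$, on a family of unit balls covering $B_{t^3}$. Since $k_*$ and $t$ are large, the total probability of failure is at most $\exp(-(\log t)^d)$.

Outside this event, using (\ref{crude}) for short and for fractional times, there is $C_1=C_1(d)$ such that
$$P_y\left(\abs{X_u-y-uv}\geq C_1\sqrt t\right)\leq1/8\;\;\textrm{for all}\;\;y\in B_{t^3}\;\;\textrm{and}\;\;u\leq t.$$
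For $y\in B_{t^2}$, apply the strong Markov property when $\abs{X_u-y-uv}$ first reaches $2C_1\sqrt t$. This gives $P_y(X_t^*\geq2C_1\sqrt t)\leq1/4\leq1/e$. Iterating, we obtain $P_x(X_t^*\geq2kC_1\sqrt t)\leq e^{-k}$ for $x\in B_1$ and integers $k\leq t$. Larger deviations are controlled by (\ref{crude}). This proves the second bound in (\ref{reg}), again with $c_0=c_0(d,\nu)$.

Finally, apply the Cauchy--Schwarz inequality to an optimal coupling for $\mathcal D_{\sqrt t}$. The tail bound just proved gives
$$\mathcal W\leq C\sqrt t\,\mathcal D_{\sqrt t}^{1/2}\leq Ct^{1/2-\epsilon_0\beta/10}\leq t^{1/2-\delta},$$
which is the first bound in (\ref{reg}).\end{proof}

Control \ref{regular} concerns Lipschitz test functions. The next proposition extends the comparison to bounded functions which have first been evolved by the diffusion.

\begin{prop}\label{p_factor} Fix a parameter, and suppose that Control \ref{regular} holds at all times in $[1,t]$. With overwhelming probability, for every bounded $f$ and every $x\in B_{t^4}$,
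$$\abs{(R_t-\oR_t)R_{t/2}f(x)}\leq t^{-\delta/4}\norm f_\infty.$$\end{prop}

\begin{proof} We may assume that $t$ is large. Set
$$T=\lceil t^{\delta/(20(C_*+1))}\rceil,\qquad\Theta=2T^{C_*+1},\qquad M=\lceil\Theta^2\rceil,\qquad\tau=t/(2M).$$
With overwhelming probability, every point of $B_{2t^5}$ satisfies the bound of Proposition \ref{t_main}, is $t$-regular, and is $u$-regular for all integers $u\in[T,t]$. We work on this event.

Define $\Phi(0)=0$, and $\Phi(D)=\Theta+\sqrt D$ for $D>0$. Let $D_1=c\sqrt\tau$ with $c$ small. We claim that if $x,y\in B_{2t^5}$ and $0<D=\abs{x-y}\leq D_1$, then there are a time $u\leq\tau$ and a coupling $(X,Y)$ of $p_u(x,\cdot)$ and $p_u(y,\cdot)$ with
\begin{equation}\label{p_f1}E\,\Phi(\abs{X-Y})\leq(1-1/\Theta)\Phi(D).\end{equation}

If $D\leq\sqrt T/2$, take $u=T$. By Proposition \ref{t_main}, we can arrange that $X=Y$ with probability at least $T^{-C_*}$. By (\ref{crude}), $E\abs{X-Y}^{1/2}\leq T$. The left side of (\ref{p_f1}) is then at most $\Theta-2T+T\leq\Theta-1$.

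If $D>\sqrt T/2$, take $u=\lceil C_2D^2\rceil$ with $C_2\geq4$. Functions with $\frac12$-H\"older seminorm at most one satisfy $\abs{D\oR_uf}\leq Cu^{-1/4}$. By Kantorovich duality for the metric $\abs{x-y}^{1/2}$, and by (\ref{reg}), there is a coupling with
$$E\abs{X-Y}^{1/2}\leq CDu^{-1/4}+2u^{1/4-\delta/2}\leq\sqrt D/2,$$
provided that $C_2$ is a sufficiently large constant. This also implies (\ref{p_f1}).

For $0\leq j\leq M$, let $N_j$ be the supremum of
$$\abs{R_{j\tau}f(x)-R_{j\tau}f(y)}/\Phi(\abs{x-y})$$
over $\norm f_\infty\leq1$ and distinct $x,y$ in the ball of radius $t^5+(M-j)t^2$. Then $N_0\leq1$. Write $R_{(j+1)\tau}=R_uR_{j\tau}R_{\tau-u}$, and use (\ref{p_f1}) and (\ref{crude}) if $\abs{x-y}\leq D_1$. We find
$$N_{j+1}\leq\max\left((1-1/\Theta)N_j+4e^{-t},\;2D_1^{-1/2}\right).$$
Hence $N_M\leq3D_1^{-1/2}\leq C\Theta^{1/2}t^{-1/4}$. Since $C\Theta^{3/2}\leq t^{\delta/8}$, for $x,y\in B_{t^5}$,
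$$\abs{R_{t/2}f(x)-R_{t/2}f(y)}\leq t^{\delta/8-1/4}\left(1+\abs{x-y}^{1/2}\right)\norm f_\infty.$$
Integrate this against an optimal coupling of $p_t(x,\cdot)$ and $\op_t(x,\cdot)$. By (\ref{reg}) and (\ref{crude}), for $x\in B_{t^4}$ the quantity in the statement is at most $(t^{\delta/8-1/4}(1+t^{1/4-\delta/2})+4e^{-t})\norm f_\infty$, which suffices.\end{proof}

We can now pass to the next scale. To first order, the error is a sum of local random variables. Their mean is absorbed in the parameter, and their fluctuations average out.

\begin{prop}\label{p_step} If Control \ref{strong} holds at level $n\geq n_*$, then the sequence of parameters can be extended so that it holds at level $n+1$.\end{prop}

\begin{proof} We use the parameter $(a,v)=(a_n,v_n)$, and write
$$s=L_n,\quad t=s^2,\quad\ell=\ell_n,\quad m=\ell^2,\quad r=\ell s,\quad\kappa=\kappa_t,\quad S=R_t-\oR_t,\quad\mathcal E=\ell^{1/10}s^{-1/4}.$$
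By Proposition \ref{p_regular}, Control \ref{regular} holds on $[1,t]$. Apply it on two consecutive time intervals, and use the Cauchy--Schwarz inequality with the polynomial moment bounds given by (\ref{crude}). This yields
\begin{equation}\label{p_s1}\left\|E_0\left[(1+X^*_{2t}/s)^3;\;X^*_{2t}\geq2\kappa s\right]\right\|_{L^q}\leq s^{-10}.\end{equation}
Suppose that $F$ is deterministic, that $\norm F_\infty\leq C\kappa^3$, and that $\norm{SF(y)}_{L^q}\leq\lambda$ for every $y$. Taking a net of mesh $s^{-2}$, and using (\ref{gradient}) and $s^{6d/q}\leq\ell^{1/30}$, we have for every $y$
\begin{equation}\label{p_s2}\Big\|\sup_{B_{t^2}(y)}\abs{SF}\Big\|_{L^q}\leq C\ell^{1/30}\lambda+C\kappa^3s^{-2}.\end{equation}

\emph{Step 1: Linearization.} Fix $f$ with $\abs f_r\leq1$. Let $f_i=\oR_t^{m-1-i}f$ and $g_i=Sf_i$, so that $\abs{f_i}_r\leq1$ and
$$R_t^mf-\oR_t^mf=\sum_{i=0}^{m-1}R_t^ig_i.$$
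To estimate $g_i(y)$, subtract the constant $f_i(y+tv)$ from $f_i$, and multiply by a smooth cutoff which equals one on $B_{3\kappa s}(y+tv)$ and vanishes outside $B_{6\kappa s}(y+tv)$. The result has $\abs\cdot_s$ norm at most $C\kappa/\ell$. By Control \ref{strong}, stationarity and (\ref{p_s1}), we get $\norm{g_i(y)}_{L^q}\leq C\kappa s^{-1/4}/\ell$. So (\ref{p_s2}) gives
\begin{equation}\label{p_s3}\Big\|\sup_{B_{t^2}(y)}\abs{g_i}\Big\|_{L^q}\leq\mathcal E/\ell.\end{equation}
For $i\geq1$,
$$R_t^ig_i-\oR_t^{i-1}R_tg_i=\sum_{j=0}^{i-2}\oR_t^jSR_t^{i-1-j}g_i.$$
When we evaluate this at the origin, (\ref{crude}) allows us to replace $g_i$ by $g_i\mathbf 1_{B_{t^2}}$, and to restrict the integration in $\oR_t^j$ to $B_{t^4}$, with an error $Ce^{-t}$ in each term. Every $S$ is followed by at least one $R_t$, so Proposition \ref{p_factor} applies. Its exceptional event contributes at most $s^{-10}$ in $L^q$. Since $m^2t^{-\delta/4}\leq1$, we conclude from (\ref{p_s3}) that
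\begin{equation}\label{p_s4}\Big\|R_t^mf(0)-\oR_t^mf(0)-\sum_{i=1}^{m-1}\oR_t^{i-1}Y_i(0)\Big\|_{L^q}\leq C\mathcal E/\ell,\end{equation}
where
$$Y_i(y)=R_tg_i(y)=E_y\left[f_i(X_{2t})-\oR_tf_i(X_t)\right].$$

\emph{Step 2: The fluctuations.} By (\ref{p_s3}) and (\ref{crude}), $\norm{Y_i(y)}_{L^q}\leq C\mathcal E/\ell$. Define $\tilde Y_i(y)$ by restricting the last expectation to the event $X^*_{2t}<2\kappa s$. It depends only on the coefficients in $Q_{4\kappa s}(y)$, and it differs from $Y_i(y)$ by at most $2s^{-10}$ in $L^q$.

Partition $\Rd$ into the Voronoi cells $U$ of a maximal $s$-separated set for $\norm\cdot_v$. Let $\op_{it}(U)$ be the mass given to $U$ by $\op_{it}(0,\cdot)$, which is a Dirac mass for $i=0$. Let $\mathcal G(U)=\sum_{i<m}\op_{it}(U)$. By Proposition \ref{green},
$$\sum_U\mathcal G(U)^2\leq2\sum_{i<m}\sup_U\sum_{j\geq i}\op_{jt}(U)\leq C\sum_{i<m}(1+i)^{-1/2}\leq C\ell.$$
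The contribution of $U$ to $\sum_i\oR_t^{i-1}(\tilde Y_i-\EE\tilde Y_i)(0)$ is centered, with $L^q$ norm at most $C\mathcal G(U)\mathcal E/\ell$. The cells split into $C\kappa^{d+1}$ families, within each of which these contributions are independent. The Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{p_s5}\Big\|\sum_{i=1}^{m-1}\oR_t^{i-1}(Y_i-\EE Y_i)(0)\Big\|_{L^q}\leq C\kappa^{d+1}\ell^{-1/2}\mathcal E.\end{equation}

\emph{Step 3: The mean.} Define a signed measure of total mass zero by $\mathfrak m(F)=\EE(R_tSF(0))$. By stationarity, $\EE Y_i(y)=\mathfrak m(f_i(y+\cdot))$. Since convolutions commute,
$$\sum_{i=1}^{m-1}\oR_t^{i-1}\EE Y_i(0)=(m-1)\,\mathfrak m(f_1).$$
Write $w=z-2tv$, and suppose that $\abs{D^kF(z)}\leq s^{-k}(1+\abs w/s)^3$ for $0\leq k\leq3$. By (\ref{p_s1}), cutting off $F$ smoothly between $\abs w=4\kappa s$ and $\abs w=8\kappa s$ changes $\mathfrak m(F)$ by at most $Cs^{-10}$. The truncated function has $\abs\cdot_s$ norm at most $C\kappa^3$. Control \ref{strong} and (\ref{p_s2}) therefore give $\abs{\mathfrak m(F)}\leq\mathcal E$.

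In particular, $V=\mathfrak m(w)$ and $M=\mathfrak m(w\otimes w)$ satisfy $\abs V\leq C\mathcal Es$ and $\abs M\leq C\mathcal Es^2$. The remainder in the second order Taylor expansion of $f_1$ at $2tv$ is $C\ell^{-3}$ times a function $F$ as above. So, with $\mathcal L=V\cdot D+\frac12\tr(MD^2)$,
$$\abs{\mathfrak m(f_1)-\mathcal Lf_1(2tv)}\leq C\mathcal E\ell^{-3}.$$
Now $\oR_t^mf=\oR_{2t}f_1$. The gradient and the Hessian of this function at $0$ differ from those of $f_1$ at $2tv$ by at most $Cs^2r^{-3}$ and $Csr^{-3}$ respectively. It follows that
\begin{equation}\label{p_s6}\abs{(m-1)\,\mathfrak m(f_1)-m\,\mathcal L\oR_t^mf(0)}\leq C\mathcal E/\ell.\end{equation}

Define $a_{n+1}=a+M/t$ and $v_{n+1}=v+V/t$. These do not depend on $f$, and
$$\abs{a_{n+1}-a_n}+s\abs{v_{n+1}-v_n}\leq C\mathcal E\leq s^{-1/8}.$$
Since these increments are summable and $n_*$ is large, $(a_{n+1},v_{n+1})$ is a parameter. Along the segment joining the two parameters, $\oR_{r^2}f(0)$ has first derivative $m\mathcal L\oR_{r^2}f(0)$ and second derivative $m^2\mathcal L^2\oR_{r^2}f(0)$. By Gaussian smoothing, the latter is at most $C(\ell\mathcal E)^2\leq C\mathcal E/\ell$. Combining this with (\ref{p_s4}), (\ref{p_s5}) and (\ref{p_s6}),
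$$\big\|\big(R_{r^2}-\oR_{r^2}^{a_{n+1},v_{n+1}}\big)f(0)\big\|_{L^q}\leq C\kappa^{d+1}\ell^{-2/5}s^{-1/4}\leq(\ell s)^{-1/4},$$
because $s\geq L_{n_*}$ is large.\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}] By Propositions \ref{p_regular} and \ref{p_step}, Control \ref{strong} holds at every level. The parameters converge to a limit $(\overline a,\overline v)$, which is $n$-admissible for every $n$. Apply Proposition \ref{p_regular} to this limit.\end{proof}

\section{The Identification of the Invariant Measure}

From now on the parameter is $(a,v)=(\overline a,\overline v)$, so Propositions \ref{t_main} and \ref{p_factor} apply at all large times. For $t\geq1$ define
$$\phi_t(x)=p_t(x,0)\;\;\textrm{and}\;\;\rho_t=\int_{\Rd}\phi_t(x)\;dx.$$
Then $\phi_{t+u}=R_t\phi_u$, so $\norm{\phi_t}_\infty$ is nonincreasing. By (\ref{gradient}) and (\ref{far}), $\phi_t\leq C$ and $\rho_t\leq Ct^d$. By stationarity, $\EE\rho_t=1$.

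Let $U_t=B_{2\kappa_t\sqrt t}(-tv)$. If $x\notin U_t$ is $t$-regular, then (\ref{aronson}) and (\ref{reg}) give $\phi_t(x)=E_xp_1(X_{t-1},0)\leq Ce^{-c\kappa_t}$. We use this for $x\in B_{t^2}$, and (\ref{far}) elsewhere. Thus, with overwhelming probability,
\begin{equation}\label{o_local}\int_{\Rd\setminus U_t}\phi_t\leq t^{-d}\;\;\textrm{and}\;\;\int_{\Rd\setminus U_{2t}}\phi_{2t}\leq t^{-d}.\end{equation}
For $u\geq t$ we have $\phi_u=R_{t/2}\phi_{u-t/2}$. By Proposition \ref{p_factor} on $B_{t^4}$, and by (\ref{far}) elsewhere, with overwhelming probability
\begin{equation}\label{o_factor}\norm{(R_t-\oR_t)\phi_u}_\infty\leq t^{-\delta/4}\norm{\phi_{u/2}}_\infty+e^{-t}\;\;\textrm{for all}\;\;t\leq u\leq t^2.\end{equation}
Let $\mathcal T$ be the smallest large power of two such that (\ref{o_local}) and (\ref{o_factor}) hold for all dyadic $t\geq\mathcal T$. Then
\begin{equation}\label{o_T}\PP(\mathcal T>t)\leq C\exp(-c(\log t)^d).\end{equation}

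\begin{prop}\label{o_limit} Almost surely, $\rho_t$ converges along dyadic times to a limit $\rho\leq C\mathcal T^d$. For every dyadic $t$,
$$\rho_t+t^{d/2}\norm{\phi_t}_\infty\leq C\mathcal T^d,$$
and if $t\geq\mathcal T$ then $\abs{\rho-\rho_t}\leq C\mathcal T^dt^{-\delta/5}$.\end{prop}

\begin{proof} Let $H_t=t^{d/2}\norm{\phi_t}_\infty$, and let $t\geq\mathcal T$ be dyadic. By (\ref{o_factor}) with $u=t$,
$$\norm{\phi_{2t}-\oR_t\phi_t}_\infty\leq Ct^{-d/2-\delta/4}(1+H_{t/2}).$$
Since $\norm{\oR_t\phi_t}_\infty\leq Ct^{-d/2}\rho_t$, there is a constant $C_3\geq1$ with
\begin{equation}\label{o_1}H_{2t}\leq C_3\rho_t+Ct^{-\delta/4}(1+H_{t/2}).\end{equation}
By (\ref{o_local}), both $\phi_{2t}$ and $\oR_t\phi_t$ have mass at most $Ct^{-d}$ outside $B_{10\kappa_t\sqrt t}(-2tv)$. The total mass of $\oR_t\phi_t$ is $\rho_t$. Integrating the first estimate over this ball,
\begin{equation}\label{o_2}\abs{\rho_{2t}-\rho_t}\leq Ct^{-\delta/5}(1+H_{t/2}).\end{equation}
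Let $Z_t$ be the maximum of $1$, $\rho_u$ and $H_u/C_3$ over dyadic $u\leq t$. By (\ref{o_1}) and (\ref{o_2}), $Z_{2t}\leq(1+Ct^{-\delta/5})Z_t$ for $t\geq\mathcal T$. Therefore $\sup_tZ_t\leq CZ_{\mathcal T}\leq C\mathcal T^d$. The remaining claims follow by summing (\ref{o_2}).\end{proof}

\begin{prop}\label{o_llt} The estimate (\ref{i_llt_1}) holds with $\gamma=\delta/(80d)$. Moreover, $\rho_t\to\rho$ in $L^1(\Omega)$ as $t\to\infty$ through all real values.\end{prop}

\begin{proof} Let $\lambda=4\gamma$, and let $T$ be large. Choose a dyadic $t'\in[T^{1-\lambda},2T^{1-\lambda})$, and write $T-t'=mt$ with $t\in[t'/2,t']$ and an integer $m\leq2T^\lambda$. With overwhelming probability, (\ref{o_factor}) holds at $t$ and $\mathcal T^d\leq T^{\lambda/10}$. On this event, the identity
$$\phi_T-\oR_{T-t'}\phi_{t'}=\sum_{j=0}^{m-1}\oR_{jt}(R_t-\oR_t)\phi_{T-(j+1)t}$$
and Proposition \ref{o_limit} give
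$$\norm{\phi_T-\oR_{T-t'}\phi_{t'}}_\infty\leq Cm\,t^{-\delta/4}\mathcal T^d(t')^{-d/2}\leq T^{-d/2-\delta/10}.$$
For $y\in U_{t'}$ and every $x$,
$$\abs{\op_{T-t'}(x,y)-\op_T(x,0)}\leq C\kappa_TT^{-d/2}\sqrt{t'/T}.$$
So, by (\ref{o_local}) at $t'$,
$$\sup_x\abs{\oR_{T-t'}\phi_{t'}(x)-\rho_{t'}\op_T(x,0)}\leq C\kappa_T\mathcal T^dT^{-d/2-\lambda/2}.$$
Finally, $\abs{\rho_{t'}-\rho}\leq T^{-\delta/10}$. These bounds prove (\ref{i_llt_1}).

Integrate the resulting estimate over $U_T$, and use (\ref{o_local}) at $T$. This shows that $\abs{\rho_T-\rho}\leq T^{-\gamma/2}$ with overwhelming probability. Since $\rho_T\leq CT^d$, and since $\rho$ is integrable by (\ref{o_T}), the convergence holds in $L^1(\Omega)$.\end{proof}

\section{The Proof of Invariance and Uniqueness}

We write $\rho(x)=\rho(\tau_x\omega)$, and define $d\pi=\rho\,d\PP$.

\begin{prop}\label{u_invariant} The measure $\pi$ is the unique invariant probability measure which is absolutely continuous with respect to $\PP$. It is ergodic and equivalent to $\PP$. For every $t>0$, almost surely,
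\begin{equation}\label{u_fixed}\rho=\int_{\Rd}\rho(x)p_t(x,0)\;dx.\end{equation}\end{prop}

\begin{proof} For $f\in L^1(\Omega)$, let $R_t^*f(\omega)=\int f(\tau_x\omega)p_t(x,0)\,dx$. By stationarity, $R_t^*$ is the adjoint of the transition operator of the process $\tau_{X_t}\omega$. It is positive and preserves expectations, and the invariant densities are the probability densities fixed by every $R_t^*$. We have $R_t^*\rho_u=\rho_{t+u}$. Letting $u\to\infty$ and using Proposition \ref{o_llt}, we obtain $\EE\rho=1$ and (\ref{u_fixed}).

The rest is a standard argument. Let $f\geq0$ be a fixed point. Since $p_t>0$, the event $f=0$ implies almost surely that $f(\tau_x\omega)=0$ for almost every $x$. The latter event is translation invariant. By ergodicity of $\{\tau_x\}$, either $f=0$ or $f>0$ almost surely. In particular $\rho>0$.

If $\rho'$ is another invariant density, then $R_t^*(\rho-\rho')^\pm\geq(\rho-\rho')^\pm$, and equality holds because the expectations agree. These two fixed points cannot both be positive, so one vanishes. As $\EE\rho=\EE\rho'$, we get $\rho=\rho'$. Finally, conditioning $\pi$ on an invariant set of positive measure gives an absolutely continuous invariant measure. This must be $\pi$, which proves ergodicity.\end{proof}

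\begin{proof}[Proof of Theorem \ref{i_main}] It remains to prove (\ref{i_tail}). The bound on $\PP(\rho\geq e^h)$ follows from $\rho\leq C\mathcal T^d$ and (\ref{o_T}).

For the lower tail, let $T$ be a large integer, $B=B_{\sqrt T/2}(-z_T)$ and $x_0=-z_T-Tv$. With overwhelming probability $x_0$ is $T$-regular, and then $P_{x_0}(X_T\in B)\geq c$. By (\ref{i_llt_1}), stationarity and Markov's inequality, with overwhelming probability the bound
$$p_T(x_0,y)\leq CT^{-d/2}\rho(y)+T^{-d/2-\gamma}$$
holds for all $y\in B$ outside a set of volume at most $1/T$. On that set we use $p_T\leq C$. Integrating over $B$ gives
$$c\leq CT^{-d/2}\int_B\rho(y)\;dy+CT^{-\gamma},\;\;\textrm{and so}\;\;\int_B\rho(y)\;dy\geq1.$$
By Proposition \ref{t_main}, with overwhelming probability $p_T(x,0)\geq T^{-C_*}$ for every $x\in B$. Then (\ref{u_fixed}) gives $\rho\geq T^{-C_*}$. Thus
$$\PP(\rho<T^{-C_*})\leq C\exp(-c(\log T)^d),$$
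which completes the proof.\end{proof}

\begin{proof}[Proof of Theorem \ref{i_llt}] The estimate (\ref{i_llt_1}) is in Proposition \ref{o_llt}. By Theorem \ref{induction} and the Borel--Cantelli lemma, almost surely every point of $B_{t^2}$ is $t$-regular for all sufficiently large dyadic $t$. Fix such an environment and a time horizon $T$. Given $\epsilon$, choose a dyadic $t$ with $t\leq\epsilon^{-2/(1+\delta)}<2t$.

The interval $[0,T/\epsilon^2]$ is covered by $O(t^\delta)$ steps of duration $t$. With probability tending to one, $X$ remains in $B_{t^2}$ during this time. Couple each increment of $X$ optimally for $\mathcal W$ with that of a Brownian motion with drift $\overline v$ and covariance $\overline a$. Up to the exit from $B_{t^2}$, the expected total discrepancy is $O(t^\delta t^{1/2-\delta})=o(1/\epsilon)$. By (\ref{reg}), with probability tending to one, both recentered processes move by at most $\kappa_t\sqrt t=o(1/\epsilon)$ within every step. This proves the invariance principle.

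In particular $X_t/t\to\overline v$ in probability. The ergodic theorem under $\pi$ gives $X_t/t\to-\int b(0)\,d\pi$, which identifies $\overline v$.\end{proof}

\section{A Proof of Optimality}

The example contains the traps of \cite{S1}, that is, balls in which the drift points towards the center.

\begin{proof}[Proof of Theorem \ref{i_sharp}] Let $\Pi_j^\pm$, for $1\leq j\leq d$, be independent Poisson processes of unit intensity. Set $A=I$ and
$$b_j(x)=\frac\eta{\sqrt d}\left((1-\operatorname{dist}(x,\Pi_j^+))_+-(1-\operatorname{dist}(x,\Pi_j^-))_+\right).$$
The law of $b$ is invariant under permutations and reflections of the coordinates. For small $\eta$, it satisfies the hypotheses of Theorem \ref{i_main} with $\nu=2$ and $R=3$. In this proof, constants may depend on $\eta$.

For large $r$, let $E_r$ be the event that, for each $j$ and each sign, $\Pi_j^\pm\cap B_{r+2}\subset\{\pm x_j\geq1\}$, and every point of $B_r\cap\{\pm x_j\geq2\}$ is within distance $1/2$ of $\Pi_j^\pm$. Then $\PP(E_r)\geq\exp(-Cr^d)$. On $E_r$, with $\lambda=\eta/(2d)$,
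$$b(x)\cdot x\geq\lambda\abs x\;\;\textrm{for}\;\;2\sqrt d\leq\abs x<r.$$
Let $r_1=2d/\lambda$. Choose a smooth $\chi\geq0$ which vanishes on $[0,1]$ and on $[r,\infty)$, equals one on $[2,r-1]$, and is nonincreasing on $[r-1,r]$. Its restriction to $[0,2]$ is taken independent of $r$. Set
$$\varphi(x)=\int_{\abs x}^\infty e^{\lambda s/2}\chi(s)\;ds\;\;\textrm{and}\;\;\mathcal A\varphi=\tfrac12\Delta\varphi-b\cdot D\varphi.$$
On $E_r$ we have $\abs{\mathcal A\varphi}\leq C$ on $B_{r_1}$, and $\mathcal A\varphi(x)\geq\frac\lambda2e^{\lambda\abs x/2}\chi(\abs x)$ outside $B_{r_1}$.

By (\ref{u_fixed}) and stationarity, $\int\rho\,(R_t\varphi-\varphi)\,dx=0$ almost surely for all rational $t>0$. Since $\varphi$ is smooth and compactly supported, we may divide by $t$ and let $t\to0$, which gives $\int\rho\,\mathcal A\varphi\,dx=0$. Therefore, on $E_r$,
$$e^{\lambda r/2}\int_{B_{r-1}\setminus B_{r-2}}\rho\;dx\leq C\int_{B_{r_1}}\rho\;dx.$$

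If $\int_{B_{r_1}}\rho\,dx\geq e^{\lambda r/4}$, then (\ref{u_fixed}) with $t=1$ and (\ref{aronson}) give $\rho\geq ce^{\lambda r/4}$ almost everywhere in $B_{r_1}$. Otherwise, $\rho\leq Ce^{-\lambda r/4}$ on at least half of $B_{r-1}\setminus B_{r-2}$. In both cases, the set of $x\in B_r$ with $\abs{\log\rho(x)}\geq\lambda r/5$ has volume at least one. Taking expectations,
$$Cr^d\,\PP\left(\abs{\log\rho}\geq\lambda r/5\right)\geq\PP(E_r)\geq\exp(-Cr^d).$$
The theorem follows with $r=5h/\lambda$.\end{proof}

\end{document}
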